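\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\tr}{tr}
\newcommand{\vth}{\vartheta}
\newcommand{\vep}{\varepsilon}
\newcommand{\head}[1]{\begin{center}\textbf{#1}\end{center}}
\newcommand{\st}[1]{\par\medskip\textsc{#1.}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\head{The Frequency of Gram's Law}

\textbf{Annotation.} Gram's law says that a Gram interval contains exactly one zero of Hardy's function. We prove unconditionally that, on average over the phase of the Gram points, the law holds for more than $59\%$ of the intervals, while more than $4.2\%$ of the intervals are empty. The conjectured values are $66.1\%$ and $17.0\%$. For an individual phase, a weaker bound is obtained on the Riemann hypothesis.

\head{\S 1. Introduction}

Let $\vth(t)$ be the continuous branch of $\arg\bigl(\pi^{-it/2}\Gamma(\frac14+\frac{it}2)\bigr)$ with $\vth(0)=0$, and let $Z(t)=e^{i\vth(t)}\zeta(\frac12+it)$ be Hardy's function. We write $c_1\le c_2\le\ldots$ for the positive zeros of $Z(t)$, and $\gamma_1\le\gamma_2\le\ldots$ for the positive ordinates of all zeros $\varrho=\beta+i\gamma$ of $\zeta(s)$. Zeros are always counted with multiplicity.

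For $0\le\alpha<1$ and $n\ge0$, define $t_n(\alpha)>7$ by
\[
\vth(t_n(\alpha))=(n-1+\alpha)\pi,
\]
and put $G_n(\alpha)=(t_{n-1}(\alpha),t_n(\alpha)]$. We call $\alpha$ the phase. The points $t_n=t_n(0)$ are Gram's. General phases were studied by Kalpokas and Steuding \cite{KS}.

\st{Definition 1} The interval $G_n(\alpha)$ obeys Gram's law if it contains exactly one zero of $Z(t)$. The number of such $n\le N$ is denoted by $g(N;\alpha)$.

\st{Definition 2} The interval $G_n(\alpha)$ is empty if it contains no ordinate $\gamma_j$. The number of such $n\le N$ is denoted by $\nu_0(N;\alpha)$.
\medskip

Gram \cite{Gram} observed the law in 1903, and Hutchinson \cite{Hu} found the first exceptions. Titchmarsh \cite{Ti} showed that there are infinitely many. Selberg \cite{Se} stated that they form a positive proportion; for proofs see Trudgian \cite{Tr} and Korolev \cite{Ko}. Random matrix theory predicts that about $66.1\%$ of the intervals obey the law and about $17.0\%$ are empty, whatever the phase (see Fujii \cite{Fu}, Hanga and Hughes \cite{HH}).

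The proved bounds are far from these figures. Korolev's survey \cite[\S1]{Ko} records that the law was not known to hold even infinitely often. His lower bound for the proportion of empty intervals is smaller than $\exp(-e^{75})$, and he asks for constants of order $0.001$--$0.01$.

Our main result is that, on average over the phase, Gram's law is true more often than not. For all large $N$ we prove
\[
\int_0^1 g(N;\alpha)\,d\alpha>0.59N,\qquad
\int_0^1\nu_0(N;\alpha)\,d\alpha>0.042N
\]
(Theorems 1 and 2). No hypothesis on the zeros is used. The majority survives when only the twelve phases $j/12$ are averaged. It also holds without averaging if $\vth(t)$ is replaced by $\vth(t)+at$, for almost every $a$.

\begin{center}
\begin{tabular}{|l|c|c|}\hline
 & proved here & conjectured\\ \hline
law holds, mean over $\alpha$ & between $0.59$ and $0.958$ & $0.661$\\ \hline
empty, mean over $\alpha$ & more than $0.042$ & $0.170$\\ \hline
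law holds, each $\alpha$ (on RH) & more than $1/7$ & $0.661$\\ \hline
\end{tabular}
\end{center}

These results fall short in two respects. For the classical phase $\alpha=0$ we obtain only the last line of the table (Theorem 3), which assumes the Riemann hypothesis (RH). Korolev's question is answered only for empty intervals, in the mean over $\alpha$, and for the full range $n\le N$.

On RH, Theorem 1 follows quickly from Montgomery's theorem \cite{Mo} and the choice of kernel made below. To remove RH we use the unconditional pair correlation formula \cite{BGST} and the rank--trace argument found by Claude and presented by Alp\"oge and Furman \cite{AF}, in the Hilbert space form due to Lamzouri \cite{La1}. Refinements that retain the matrix of inner products of the critical zeros appear in \cite{Wa,Kn}, and Lemma 3 is of this kind. The closest results on spacing are those of Lamzouri \cite{La2} and of Ang\'on, Ross, Tang and Zhao \cite{ARTZ}. They isolate $50.8\%$ and $34.5\%$ of the zeros from all other ordinates by $1/6$ and $1/4$ of the mean spacing, respectively, by grouping close zeros into pairs and triples. Gram's law involves all gaps up to a full spacing. We replace the grouping by a tridiagonal test matrix, which loses nothing against the argument on RH with the same kernel.

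For Theorem 2 we compute the fourth moment of a Toeplitz matrix formed from the zeros, and treat the zeros off the critical line as a perturbation of small rank. Earlier explicit unconditional results on gaps are in \cite{STT,Zh,La3}. The last of these also uses the fact that zeros off the line give coincident ordinates.

Auxiliary statements are collected in \S2. Theorem 1 is proved in \S3, Theorem 2 in \S4 and Theorem 3 in \S5.

In what follows, $N\to\infty$, $T=t_N$, $L=\ln T$ and $h=2\pi/L$. The number of zeros with $0<\gamma\le T$ is $N(T)=N+O(L)\sim T/h$. We put
\[
e(u)=e^{2\pi iu},\quad u_+=\max(u,0),\quad x(t)=\frac{\vth(t)}\pi+1,\quad \tau_\varrho=\frac{\varrho-1/2}{i}.
\]
Thus $\overline{\tau_\varrho}=\tau_{1-\bar\varrho}$. A \emph{window} is an even non-negative function $w\in C_c^\infty(-\frac12,\frac12)$ with $\int w=1$. We attach to it
\[
K(z)=\int w(u)e(uz)\,du,\qquad C(w)=\int w^2+\iint|u-v|\,w(u)w(v)\,du\,dv .
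\]
For a matrix, $\|\cdot\|_k$ is the $\ell^k$-norm of its singular values.

\head{\S 2. Auxiliary lemmas}

\st{Lemma 1} \emph{For every fixed window,}
\[
\sum_{0<\gamma,\gamma'\le T}K^2\Bigl(\frac{\tau_\varrho-\tau_{\varrho'}}h\Bigr)=(C(w)+o(1))N .
\]

\st{Proof} Let $f$ be real, even, smooth and supported in $[-1,1]$, and let $\hat f(z)=\int f(u)e(-uz)\,du$. By \cite[Lemma 5]{BGST},
\[
\sum_{0<\gamma,\gamma'\le T}\hat f\Bigl(\frac{\tau_\varrho-\tau_{\varrho'}}h\Bigr)\frac4{4-(\varrho-\varrho')^2}
=\Bigl(f(0)+2\int_0^1uf(u)\,du+o(1)\Bigr)N .
\]
As in \cite{La1}, apply this to $f=w*w$ and to $f''$. The combination $f-f''/(4L^2)$ removes the weight. $\square$

\st{Lemma 2} \emph{Let $0\le c\le\frac12$ and $\vep>0$. There is a window such that $C(w)\le\frac43-\frac2{15}c+\frac{16}{21}c^2+\vep$ and, for real $y$,}
\[
K(y)\ge\sum_{j=0}^3(-1)^j\Bigl(\frac{1+c}{2j+1}-\frac{3c}{2j+3}\Bigr)\frac{(\pi y)^{2j}}{(2j)!}-\vep .
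\]

\st{Proof} Take $w_0(u)=1+c(1-12u^2)$ on $[-\frac12,\frac12]$. Then $w_0\ge0$, $\int w_0=1$, $\int w_0^2=1+\frac45c^2$, and the double integral equals $\frac13-\frac2{15}c-\frac4{105}c^2$. The cosine is at least its Taylor polynomial of degree six. This gives both assertions for $w_0$ with $\vep=0$. Now approximate $w_0$ in $L^2$ by windows. $\square$

\st{Lemma 3} \emph{Let $\mathcal Z$ be a multiset consisting of real numbers $y_1,\ldots,y_r$ and of $b$ pairs of conjugate non-real numbers. Put $A=(K(y_i-y_j))_{i,j\le r}$. Then, for every real symmetric matrix $B\le2I$,}
\[
\sum_{z,z'\in\mathcal Z}K^2(z-z')\ge4b+2\tr AB-\tr B^2 .
\]

\st{Proof} We work in the span of the functions $f_z(u)=\sqrt{w(u)}\,e(uz)$, $z\in\mathcal Z$, in $L^2$. Write $f\otimes f'$ for the operator $\langle\,\cdot\,,f'\rangle f$. Since $\langle f_z,f_{\bar z'}\rangle=K(z-z')$, the sum in the lemma equals $\tr W^2$, where $W=\sum_z f_z\otimes f_{\bar z}$ is Hermitian.

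The real points contribute to $W$ an operator $P\ge0$ with the same non-zero eigenvalues as $A$. A conjugate pair contributes
\[
\tfrac12(f_z+f_{\bar z})\otimes(f_z+f_{\bar z})-\tfrac12(f_z-f_{\bar z})\otimes(f_z-f_{\bar z}),
\]
which has trace $2$. Hence $W=P+Q_1-Q_2$, where $Q_1,Q_2\ge0$, the rank of $Q_1$ is at most $b$, and $\tr(Q_1-Q_2)=2b$.

Let $\Pi$ be the orthogonal projection onto the range of $Q_1$. Put
\[
P'=(I-\Pi)P(I-\Pi),\quad H=2\Pi+\min(P',2),\quad \psi(\lambda)=\max_{s\le2}\,(2\lambda s-s^2).
\]
Then $0\le H\le2I$ and $HQ_1=2Q_1$, so $\tr(Q_1-Q_2)H\ge4b$. Consequently
\[
\tr W^2\ge2\tr WH-\tr H^2\ge4b+4(\tr P-\tr P')+\tr\psi(P').
\]
The ordered eigenvalues of $P'$ do not exceed those of $P$, and $\psi'\le4$. The right side is therefore at least $4b+\tr\psi(P)=4b+\tr\psi(A)$. Finally, in an orthonormal eigenbasis of $A$ we have $B_{jj}\le2$ and $\tr B^2\ge\sum B_{jj}^2$. Thus $\tr\psi(A)\ge2\tr AB-\tr B^2$. $\square$
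\medskip

For $d\ge0$ put
\[
k(d)=1-1.098d^2+0.425d^4-0.085d^6,\quad p(d)=(1-d)_+,\quad \eta(d)=\min\bigl(\tfrac12,\sqrt d\,\bigr).
\]
Let $q(d)=1-d$ for $d\le\frac12$ and $q(d)=\eta(p(d))$ for $d\ge\frac12$. Let $\varphi=2kq-q^2$. The functions $p,q,\varphi$ vanish for $d\ge1$.

\st{Lemma 4} \emph{For all $d,d'\ge0$,}
\begin{equation}\label{local}
\varphi(d)+\varphi(d')-\bigl(q(d)+q(d')-1\bigr)_+^2\ge\min\bigl(1,p(d)+p(d')\bigr).
\end{equation}

\st{Proof} We have $k''(d)=0.354-2.55(1-d^2)^2$. So $k$ is concave on $[0,\frac34]$, and $k''>-0.135$ on $[\frac34,1]$. Also
\[
k(\tfrac14)>0.933,\quad k(\tfrac12)>0.75,\quad k(\tfrac34)>0.5017,\quad k'(\tfrac34)>-1.051 .
\]
We first show that
\begin{equation}\label{phi}
\varphi(d)\ge p(d)\quad(d\ge\tfrac12),\qquad
\varphi(d)\ge p(d)+(\eta(d)-d)^2\quad(d\le\tfrac12).
\end{equation}

On $[\frac12,\frac34]$ we have $\varphi=k-\frac14$, and concavity reduces the claim to the endpoints. On $[\frac34,1)$ the function $k(d)-\sqrt{1-d}$ has second derivative above $1.8$. It therefore exceeds $0.0017-0.051^2/3.6>0$. Hence $k\ge q$ and $\varphi\ge q^2=p$ there.

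For $d\le\frac12$ we have $\varphi-p=(1-d)(2k(d)-2+d)$. If $d\le\frac14$, this is at least
\[
d(1-d)(1-2.2d)\ge d(1-\sqrt d\,)^2,
\]
because $2.2\sqrt d\,(1+\sqrt d\,)<2$. If $\frac14\le d\le\frac12$, concavity gives $2k(d)-2+d\ge0.4(\frac12-d)$, and $0.4(1-d)\ge\frac12-d$. This proves (\ref{phi}).

If $d,d'\ge\frac12$, the subtracted term in (\ref{local}) vanishes, and (\ref{phi}) suffices. If $d,d'\le\frac12$ and $s=d+d'$, the left side is at least $2-s-(1-s)^2\ge1$. Finally, let $d\le\frac12\le d'$ and $p'=p(d')$. The left side is at least
\[
1-d+p'+(\eta(d)-d)^2-(\eta(p')-d)_+^2 .
\]
For $p'\le d$ this is at least $p(d)+p'$. For $p'>d$ it is at least $1$, since
\[
(\eta(p')-d)^2-(\eta(d)-d)^2\le\eta(p')^2-\eta(d)^2\le p'-d.\qquad\square
\]

The next lemma is a form of Landau's formula. We write
\[
M_X(t)=\frac{\vth'(t)}\pi-\frac1{2\pi}\sum_{n\le X}\frac{\Lambda(n)}{\sqrt n}\,(n^{it}+n^{-it}).
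\]

\st{Lemma 5} \emph{If $2\le X\le T$ and $|\xi|\le\ln X$, then}
\[
\sum_{0<\gamma\le T}e^{i\xi\tau_\varrho}=\int_0^Te^{i\xi t}M_{2X}(t)\,dt+O(\sqrt X\,L^2).
\]

\st{Proof} By conjugation we may take $\xi\ge0$. A bounded change in the limits $0$ and $T$ costs $O(\sqrt X L)$. So we may assume that $\zeta'/\zeta(\sigma+iT)\ll L^2$ for $-1\le\sigma\le2$. Integrate $e^{\xi(s-1/2)}\zeta'(s)/\zeta(s)$ around the rectangle $-1/L\le\sigma\le1+1/L$, $1\le t\le T$. The horizontal sides give $O(\sqrt XL^2)$.

On the right side, expand the Dirichlet series. The terms with $n>2X$ give $O(\sqrt XL)$. Moving the others to $\sigma=\frac12$ costs the same.

On the left side use $\frac{\zeta'}\zeta(s)=\frac{\chi'}\chi(s)-\frac{\zeta'}\zeta(1-s)$, where $\chi$ is the factor in the functional equation. The Dirichlet series gives $O(L)$. The remaining term moves to $\sigma=\frac12$ at a cost $O(L)$, and there $\chi'/\chi=-2\vth'$. Lastly, inserting the terms $n^{it}$ of $M_{2X}$ costs $O(\sqrt X)$. $\square$
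\medskip

Fix $0<\lambda<\frac12$ and let $J=[\lambda T/h]$. For a function $D$ on $[0,T]$, define the $J\times J$ matrix $\mathcal T(D)$ by
\[
\mathcal T(D)_{jl}=\frac1T\int_0^TD(t)\,e\Bigl(\frac{(j-l)t}T\Bigr)dt .
\]
If $D$ is real, the eigenvalues of $\mathcal T(D)$ are means of $D$ against probability densities whose sum is $J/T$. By Jensen's inequality,
\begin{equation}\label{jensen}
\|\mathcal T(D)\|_m^m\le\frac JT\int_0^T|D(t)|^m\,dt\qquad(m\ge1).
\end{equation}
Let $Y$ be the Hermitian $J\times J$ matrix with entries
\begin{equation}\label{Y}
Y_{jl}=\frac hT\sum_{0<\gamma\le T}e\Bigl(\frac{(j-l)\tau_\varrho}T\Bigr)-\delta_{jl}.
\end{equation}
Its moments below lie in the range treated by Rudnick and Sarnak \cite{RS}. We give a direct proof because we need a sharp cut-off in $\gamma$.

\st{Lemma 6} \emph{We have $\tr Y^2\sim\frac13\lambda^2J$ and $\tr Y^4\sim\frac4{15}\lambda^4J$.}

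\st{Proof} Let $X=T^\lambda$. By Lemma 5,
\[
\|Y-\mathcal T(hM_{2X}-1)\|_2\ll\sqrt XL^2=o(J^{1/4}).
\]
By (\ref{jensen}), $\|\mathcal T(2\vth'/L-1)\|_4=o(J^{1/4})$. Hence we may replace $Y$ by $\mathcal T(\sum_\xi a_\xi e^{i\xi t})$, where $\xi=\pm\ln n$, $n\le2X$ and $a_\xi=-\Lambda(n)/(L\sqrt n)$. Note that $\sum|a_\xi|\ll\sqrt X$.

Let $m=2$ or $4$. For $v\in\mathbb R^m$, let $R(v)$ be the diameter of the set of partial sums $0,v_1,\ldots,v_1+\cdots+v_{m-1}$. We claim that
\begin{equation}\label{trace}
\tr\prod_{j=1}^m\mathcal T(e^{i\xi_jt})=\Bigl(J-\frac T{2\pi}R(\xi)\Bigr)_+\frac1T\int_0^Te^{i(\xi_1+\cdots+\xi_m)t}\,dt+O(L^3).
\end{equation}
Put $\theta_j=\xi_jT/2\pi$. The $n$th diagonal of the $j$th factor is a constant $u_j(n)\ll(1+|n+\theta_j|)^{-1}$, and the trace equals
\[
\sum_{n_1+\cdots+n_m=0}(J-R(n))_+\prod_j u_j(n_j).
\]
Replacing $R(n)$ by $R(-\theta)=R(\theta)$ gives the main term, by Parseval's formula. This changes the weight by at most $2\sum_j\min(J,|n_j+\theta_j|)$. The sequence $\min(J,|n+\theta_j|)\,u_j(n)$ has $\ell^L$-norm $O(1)$. Each $u_j$ has $\ell^s$-norm $O(L)$ when $1/s=1-1/((m-1)L)$. Young's convolution inequality now gives (\ref{trace}).

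Multiply (\ref{trace}) by $\prod a_{\xi_j}$ and sum. The errors give $O(X^2L^3)=o(J)$. For any $\vep>0$, the terms with $\sum\xi_j\ne0$ give
\[
\ll\frac JT\sum_{\substack{n\ne n'\\ nn'\le16X^4}}\frac{T^\vep}{\sqrt{nn'}\,|\ln(n/n')|}\ll\frac{JX^2T^{2\vep}}T,
\]
which is $o(J)$ for small $\vep$.

Among the terms with $\sum\xi_j=0$, those involving a higher prime power, or one prime four times, give $o(J)$. In the others the $\xi_j$ form pairs $\pm\ln p$. We have $L^{-2}\sum_{p\le T^u}(\ln p)^2/p\to u^2/2$. Therefore
\[
J^{-1}\tr Y^2\to\lambda^2\int|u|(1-|u|)_+\,du=\lambda^2/3 .
\]
For $m=4$ there are three pairings. Two of them each contribute
\[
\lambda^4\iint|uv|\,\bigl(1-\operatorname{diam}\{0,u,v\}\bigr)_+\,du\,dv=\tfrac7{60}\lambda^4 .
\]
The third contributes $\lambda^4\iint|uv|(1-|u|-|v|)_+\,du\,dv=\frac1{30}\lambda^4$. The total is $\frac4{15}\lambda^4$. $\square$

\st{Lemma 7} \emph{For fixed $\delta>0$,}
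\[
\sum_{m\le T^{1/2-\delta}}\frac{\Lambda(m)}m\,\max_{y\le mT}\Bigl|\sum_{n\le y}\Lambda(n)e(n/m)\Bigr|\ll TL .
\]

\st{Proof} Only prime powers $m$ occur. For $m\le L^{20}$ the maximum is $O(T)$ by the Siegel--Walfisz theorem. For larger $m$, expand $e(n/m)$ in Dirichlet characters $\chi$. The Gauss sums of imprimitive characters vanish, except for the principal character to a prime modulus. So the inner sum is $\ll T+m^{-1/2}\sum_\chi^*|\psi(y,\chi)|$, where the star denotes primitive characters and $\psi(y,\chi)=\sum_{n\le y}\Lambda(n)\chi(n)$. The terms $O(T)$ give $O(TL)$ in all.

Vaughan's theorem \cite[Ch.~28]{Da} gives
\[
\sum_{m\le Q}\ {\sum_{\chi\bmod m}}^{\!\!\!*}\ \max_{y\le X}|\psi(y,\chi)|\ll(X+X^{5/6}Q+X^{1/2}Q^2)\ln^4(XQ).
\]
Hence the primitive characters with $Q/2<m\le Q$ contribute
\[
\ll L^5(TQ^{-1/2}+T^{5/6}Q^{1/3}+T^{1/2}Q).
\]
This is $O(T/L)$ for $L^{20}\le Q\le T^{1/2-\delta}$. Summation over dyadic $Q$ finishes the proof. $\square$

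\head{\S 3. The mean frequency of Gram's law}

\st{Theorem 1} \emph{For all sufficiently large $N$,}
\[
\int_0^1g(N;\alpha)\,d\alpha>0.59N .
\]

\st{Proof} Let $c_1,\ldots,c_r$ be the zeros of $Z(t)$ in $(0,T]$, and put $p_j^*=p\bigl(x(c_{j+1})-x(c_j)\bigr)$. In the variable $x$, the Gram interval containing $c_j$ is $(x(c_j)-s,\,x(c_j)-s+1]$. As $\alpha$ runs over $[0,1)$, the number $s$ runs uniformly over $(0,1]$. The zero $c_j$ is alone in this interval exactly when
\begin{equation}\label{arc}
p_j^*<s\le1-p_{j-1}^* .
\end{equation}
This arc has length $\ell_j=(1-p^*_{j-1}-p^*_j)_+$. Hence $\int_0^1g(N;\alpha)\,d\alpha\ge\sum_{1<j<r}\ell_j-O(1)$.

Put $d_j=(c_{j+1}-c_j)/h$ for $1\le j<r$, and $d_0=d_r=1$. Write $p_j=p(d_j)$ and $q_j=q(d_j)$. We have $hx'(t)=1+o(1)$ uniformly for $T/L\le t\le T$. So $p_j^*=p_j+o(1)$ uniformly, apart from $o(N)$ values of $j$, and
\begin{equation}\label{ell}
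\sum_{1<j<r}\ell_j=r-\sum_{j=1}^r\min(1,p_{j-1}+p_j)+o(N).
\end{equation}

Take the window of Lemma 2 with $c=0.416$. The coefficients of $y^2,y^4,y^6$ in that lemma are $-1.0975$, $0.4258$, $-0.0849$ to four places. Thus
\[
K(y)\ge k(y)-\vep,\qquad C(w)\le1.40972+\vep .
\]
We apply Lemma 3 to the numbers $\tau_\varrho/h$ with $0<\gamma\le T$, so that $r+2b=N(T)$. Let $B$ be the symmetric tridiagonal matrix with
\[
B_{j,j+1}=q_j,\qquad B_{jj}=1-\sigma_j,\qquad \sigma_j=(q_{j-1}+q_j-1)_+ .
\]
Its entries are non-negative and its row sums are at most $2$. Hence $B\le2I$. Since $K(0)=1$,
\begin{align*}
2\tr AB-\tr B^2&=\sum_{j=1}^r(1-\sigma_j^2)+2\sum_{j=1}^{r-1}\bigl(2K(d_j)q_j-q_j^2\bigr)\\
&\ge r+\sum_{j=1}^r\bigl(\varphi(d_{j-1})+\varphi(d_j)-\sigma_j^2\bigr)-4\vep r .
\end{align*}
Lemmas 1, 3 and 4 together with (\ref{ell}) now give
\begin{align*}
(C(w)+4\vep+o(1))N&\ge4b+r+\sum_{j=1}^r\min(1,p_{j-1}+p_j)\\
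&=2N-\sum_{1<j<r}\ell_j+o(N).
\end{align*}
For small $\vep$ and large $N$ it follows that
\begin{equation}\label{main}
\sum_{1<j<r}\ell_j>0.5902N .
\end{equation}
This proves the theorem. $\square$

\st{Corollary 1} \emph{For large $N$ we have $\frac1{12}\sum_{j=0}^{11}g(N;j/12)>0.506N$.}
\medskip

Indeed, an arc of length $\ell$ contains at least $12\ell-1$ of twelve equally spaced points, and we apply (\ref{main}).

\st{Corollary 2} \emph{For almost every real $a$, the points defined by $\vth(t)+at\in\pi\mathbb Z$ have the following property: for large $N$, more than $0.59N$ of the first $N$ intervals between them contain exactly one zero of $Z(t)$.}

\st{Proof} Fix a large integer $m$, and shorten each arc (\ref{arc}) by $1/m$ at both ends. The term $at$ changes normalized gaps by a factor $1+o(1)$. So for large $j$, the zero $c_j$ is alone whenever $x(c_j)+ac_j/\pi$ lies in the shortened arc modulo $1$. Minorize the indicator of this arc by Selberg's polynomial of degree $m$ \cite[Ch.~1]{Ten}. It has bounded coefficients and mean at least $\ell_j-3/m$.

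By (\ref{main}) it suffices to show, for each integer $l\ne0$ and each fixed bounded sequence $b_j$, that $\sum_{c_j\le T}b_je^{2ilac_j}=o(N)$ for almost all $a$. A unit interval contains $O(L)$ zeros. Hence the mean square of this sum over a unit range of $a$ is $O(TL^2)$. By the Borel--Cantelli lemma, the sum is almost surely $O(T)$ as $T$ runs over the squares. Between consecutive squares it changes by $O(\sqrt TL)$. $\square$

\head{\S 4. Empty Gram intervals}

A zero off the critical line may add a very large matrix to $Y$, but that matrix has rank one. Such zeros also come in pairs with equal ordinates, and so they force empty intervals elsewhere. These two facts take the place of a zero-density theorem.

\st{Theorem 2} \emph{For all sufficiently large $N$,}
\[
\int_0^1\nu_0(N;\alpha)\,d\alpha>0.042N .
\]

\st{Proof} The zeros with $0<\gamma\le T$ off the critical line form $b$ pairs $\varrho,1-\bar\varrho$. Replace each pair by a single point at its ordinate, and keep the ordinates of the critical zeros. We obtain a multiset $\Gamma$ of $N(T)-b$ points on the circle $\mathbb R/T\mathbb Z$.

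Let $n(t)$ be the number of these points in $(t-\frac h2,t+\frac h2]$, and let $E$ be the measure of the set where $n(t)=0$. Since $\int n=T-hb+o(T)$, we have
\begin{equation}\label{E}
hb\le E+o(T),\qquad\int_0^T|n(t)-1|\,dt=2E-hb+o(T).
\end{equation}

Define $Y_1$ by (\ref{Y}), with the points of $\Gamma$ in place of the $\tau_\varrho$. Then $Y-Y_1$ has rank at most $3b$, and
\[
(Y_1)_{jl}=\frac{\pi u}{\sin\pi u}\,\mathcal T(n-1)_{jl},\qquad u=\frac{(j-l)h}T,\quad|u|<\frac12 .
\]
Expand $\pi u/\sin\pi u=\sum_m\beta_me(mu)$ on $[-\frac12,\frac12]$. The function is even and convex, so two integrations by parts give $(-1)^m\beta_m\ge0$. Taking $u=\frac12$, we find $\sum|\beta_m|=\pi/2$. Multiplying the entries of a matrix by $e(mu)$ is conjugation by a diagonal unitary matrix. Therefore (\ref{jensen}) and (\ref{E}) yield
\begin{equation}\label{Y1}
\|Y_1\|_1\le\frac\pi2\cdot\frac JT\,\bigl(2E-hb+o(T)\bigr).
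\end{equation}

Put $a=\frac25$ and $\Phi(y)=\frac{3y^2}{2a}-\frac{y^4}{2a^3}$. For $y\ge0$ we have
\[
y-\Phi(y)=\frac{y(y-a)^2(y+2a)}{2a^3}\ge0,\qquad\Phi(y)\le\frac{9a}8=0.45 .
\]
The singular values, in decreasing order, satisfy $s_{j+3b}(Y)\le s_j(Y_1)$. We use the second bound for the $3b$ largest singular values of $Y$ and the first bound for the rest. This gives
\[
\tr\Phi(Y)\le\|Y_1\|_1+1.35b .
\]
Divide by $J\sim\lambda T/h$ and apply Lemma 6, (\ref{Y1}) and (\ref{E}):
\[
\frac54\lambda^2-\frac{25}{12}\lambda^4
\le\frac{\pi E}T+\Bigl(\frac{1.35}\lambda-\frac\pi2\Bigr)\frac{hb}T+o(1)
\le\Bigl(\frac\pi2+\frac{1.35}\lambda\Bigr)\frac ET+o(1).
\]
Letting $\lambda\to\frac12$, we obtain
\[
\liminf\frac ET\ge\frac{35/192}{\pi/2+2.7}>0.0426 .
\]

It remains to return to Gram intervals. Put $\delta_j=x(\gamma_{j+1})-x(\gamma_j)$. On average over $\alpha$, the gap $(\gamma_j,\gamma_{j+1})$ contains $(\delta_j-1)_+$ whole intervals $G_n(\alpha)$. The gaps are bounded, so $E=\sum(\gamma_{j+1}-\gamma_j-h)_++O(1)$, the sum being over $\gamma_{j+1}\le T$. Since $\int_0^T|x'(t)-1/h|\,dt\ll T$, we conclude that
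\[
\int_0^1\nu_0(N;\alpha)\,d\alpha\ge\sum_{\gamma_{j+1}\le T}(\delta_j-1)_+-O(1)=\frac Eh+o(N).\qquad\square
\]

\st{Corollary} \emph{For large $N$ we have $\sum_{j\le N}|\delta_j-1|>0.085N$.}
\medskip

This follows from the proof, because $\sum_{j\le N}(\delta_j-1)=O(L)$.

\head{\S 5. Gram's law for a fixed phase}

For a fixed phase, many zeros might lie close to the Gram points. We give such zeros a small weight. The price is a twisted form of Montgomery's theorem. Its treatment by stationary phase and the large sieve follows Conrey, Ghosh and Gonek \cite{CGG} and Bui and Heath-Brown \cite{BH}.

\st{Lemma 8} \emph{Assume RH. Fix a window and a function $\omega\in C_c^\infty(0,1)$, and put $F(t)=\omega(t/T)e^{2i\vth(t)}$. Then}
\[
\sum_\gamma F(\gamma)\ll T,\qquad
\sum_{\gamma,\gamma'}F\Bigl(\frac{\gamma+\gamma'}2\Bigr)K^2\Bigl(\frac{\gamma-\gamma'}h\Bigr)\ll T .
\]

\st{Proof} Call a quantity negligible if it is $O(T^{-A})$ for every $A$. Let $\tilde F(\xi)=\int F(t)e^{-i\xi t}\,dt$. Integration by parts shows that $\tilde F$ and its derivatives are negligible and rapidly decreasing outside a range $\xi=L+O(1)$. Inside this range, stationary phase at $t=2\pi y$ gives
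\begin{equation}\label{sp}
\tilde F(\ln y)=2\pi\sqrt y\,e(-y)\,\omega(2\pi y/T)+O(T^{-1/2}).
\end{equation}

We use the explicit formula \cite[Theorem 5.12]{IK}: if $\tilde\Psi\in C_c^\infty(-2L,2L)$, then
\[
\sum_\gamma\Psi(\gamma)=\int\Psi(t)M(t)\,dt+\Psi(\tfrac i2)+\Psi(-\tfrac i2),\qquad M=M_{T^2}.
\]
Cut off $\tilde F$ smoothly outside $\xi=L+O(1)$, and call the resulting function $F_1$. On the real line, $(1+t^2)(F-F_1)$ is negligible. In the strip $|\mathrm{Im}\,t|\le1$, the function $F_1$ is $O(T)$, and it is negligible when $|\mathrm{Re}\,t|\le\sqrt T$. So the formula applies in each variable. The terms at $\pm i/2$ are negligible, since $K$ decreases rapidly in horizontal strips.

The first sum is thus $\int FM+O(1)$. By (\ref{sp}) this is $\ll\sum_{n\asymp T}\Lambda(n)\ll T$. The second sum is
\[
\iint F(s)K^2(v/h)\,M(s+\tfrac v2)\,M(s-\tfrac v2)\,ds\,dv+O(1).
\]
Expand both factors $M$. In the terms containing $\vth'$ we may take $|v|\le\sqrt T$. The term with two factors $\vth'$ is negligible. In a term with one factor $\vth'$ and one integer $n$, the integral over $s$ is negligible unless $n\asymp T$. In that case it is $O(\sqrt TL)$ by the second derivative test. These terms give $O(hTL)=O(T)$.

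With $f=w*w$, the remaining terms equal
\[
\frac h{4\pi^2}\sum_{m,n\le T^2}\frac{\Lambda(m)\Lambda(n)}{\sqrt{mn}}
\sum_{\substack{\xi=\pm\ln n\\ \xi'=\pm\ln m}}\tilde F(\xi+\xi')\,f\Bigl(\frac{\xi-\xi'}{2L}\Bigr).
\]
Two minus signs give a negligible amount. Two plus signs give
\[
\ll h\sum_{mn\asymp T}\Lambda(m)\Lambda(n)\ll T .
\]
For opposite signs we may assume by symmetry that $n\asymp mT$. The support of $f$ is a compact subset of $(-1,1)$. Hence $m\le T^{1/2-\delta}$ for some fixed $\delta>0$. The error in (\ref{sp}) then contributes $O(\sqrt T)$, and the main term contributes a constant times
\[
h\sum_m\frac{\Lambda(m)}m\sum_n\Lambda(n)\,e\Bigl(-\frac nm\Bigr)\,\omega\Bigl(\frac{2\pi n}{mT}\Bigr)f\Bigl(\frac{\ln mn}{2L}\Bigr).
\]
This is $O(T)$ by partial summation and Lemma 7. $\square$

\st{Theorem 3} \emph{Assume RH. Then $g(N;\alpha)>N/7$ for all large $N$, uniformly in $\alpha$.}

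\st{Proof} Take the window of Lemma 2 with $c=\frac14$. Then $C(w)\le1+\frac{73}{210}+\vep$ and
\[
K(d)\ge1-1.316d^2+0.579d^4-0.128d^6-\vep .
\]
Also $0.99\cos\frac{\pi d}2\le0.99-1.221d^2+0.252d^4$. With $y=d^2$, the difference of the two polynomials is
\[
0.01-0.095y+0.327y^2-0.128y^3 .
\]
For $y\le\frac12$ this is at least $0.01-0.095y+0.263y^2>0$. For $\frac12\le y\le1$ it is at least $0.01+y(0.199y-0.095)>0$. So for small $\vep$ we have $K(d)>0.99\cos\frac{\pi d}2$ on $[0,1]$.

Consider an interval $G_n(\alpha)$. Let $y_1,\ldots,y_m\in(-\frac12,\frac12]$ be the positions of its zeros in the variable $x$, measured from the centre. The numbers $\cos\pi y_j$ are non-negative. Hence
\[
\sum_j\cos^2\pi y_j-2\sum_{j\ne l}\cos^2\frac{\pi(y_j+y_l)}2\cos^2\frac{\pi(y_j-y_l)}2
=\sum_j\cos^2\pi y_j-\sum_{j<l}(\cos\pi y_j+\cos\pi y_l)^2
\]
is at most $1$ if $m=1$, and at most $0$ otherwise.

Choose $\omega\in C_c^\infty(0,1)$ with $0\le\omega\le1$ and $\int\omega>1-\vep$. Put
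\[
\Omega(t)=\omega(t/T)\sin^2(\vth(t)-\pi\alpha).
\]
Multiply the last inequality by $\omega(t_n(\alpha)/T)$ and sum over $n$. Within one interval, $\omega$ is constant and $\vth$ is linear up to $O(1/T)$, and $(\gamma-\gamma')/h=x(\gamma)-x(\gamma')+O(1/L)$. Pairs from different intervals may be added to the subtracted sum, as their terms are non-negative. We get
\[
g(N;\alpha)\ge\sum_j\Omega(\gamma_j)-\frac2{0.99^2}\sum_{j\ne l}\Omega\Bigl(\frac{\gamma_j+\gamma_l}2\Bigr)K^2\Bigl(\frac{\gamma_j-\gamma_l}h\Bigr)-o(N).
\]
Now $2\Omega(t)=\omega(t/T)-\mathrm{Re}\,\bigl(e(-\alpha)F(t)\bigr)$. By Lemma 8, the terms containing $F$ give $O(T)=o(N)$. Lemma 1 bounds the rest of the double sum, so that
\[
\frac{g(N;\alpha)}N\ge\frac{1-\vep}2-\frac{C(w)-1}{0.99^2}-o(1)\ge0.145-O(\vep)-o(1).\qquad\square
\]

\st{Remark} The correlations computed in \cite{RS} cannot by themselves give a majority for a fixed phase. The determinantal process on $\frac12\mathbb Z$ with kernel $\sin\pi(y-y')/(2\pi(y-y'))$ has all these correlations \cite{LR}. Move each of its integer points by an arbitrarily small amount into the adjacent interval of the form $(2n,2n+1)$. The unit intervals then contain one site and three sites alternately. They hold exactly one point with probabilities $\frac12$ and $\frac38+\pi^{-2}$. The mean of these is $0.488\ldots<\frac12$.

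\end{document}
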